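\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Curl}{Curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\Vcal}{\mathcal{V}}

\begin{document}

\title[The anelastic limit for fluid flows with vacuum]
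{Uniform estimates and the anelastic limit for compressible fluid flows with vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\textit{AMS Subject Classification.} Primary: 35Q31. Secondary: 35R35, 35B25, 76N10.
\textit{Keywords.} Low Mach number, anelastic approximation, lake equations, physical vacuum, free boundary, weighted energy.}

\begin{abstract}
We justify the anelastic approximation for an inviscid gas which is held by a prescribed gravitational field and meets the vacuum along a free boundary. For every adiabatic exponent $\gamma>1$ and for smooth ill-prepared data without symmetry, we prove that the compressible Euler equations with a physical vacuum have a smooth solution on a time interval independent of the Mach number. As the Mach number tends to zero, these solutions converge to the solution of the degenerate anelastic equations. For well-prepared data the convergence is strong and lasts as long as the limit is smooth. A special case is the derivation of the lake equations with vanishing depth from the shallow water equations with a moving shoreline. The energy estimates control only a weighted divergence, and the full gradient is recovered from the curl.
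\end{abstract}

\maketitle

\section{Introduction}

We consider a polytropic gas in a prescribed gravitational field, in the regime where the Mach and Froude numbers are equal to a small parameter $\eps$:
\begin{equation}\label{euler}
\begin{aligned}
&\del_t\rho+\dv(\rho u)=0,\qquad \del_t\Theta+u\cdot\nabla\Theta=0,\\
&\rho(\del_tu+u\cdot\nabla u)+\eps^{-2}\nabla p=\eps^{-2}\rho\nabla w,
\qquad p=\frac{(\rho\Theta)^\gamma}{\alpha+1}.
\end{aligned}
\end{equation}
The unknowns are the density $\rho\geq0$, the velocity $u$ and the potential temperature $\Theta$. The gravitational potential is $-w(x)$, the adiabatic exponent is $\gamma>1$, and $\alpha:=1/(\gamma-1)$.

The isentropic state of rest is $u=0$, $\Theta=1$, $\rho=w_+^\alpha$. It fills the region $\Omega=\{w>0\}$, outside of which there is vacuum. If $w$ has a simple zero at the edge of this region, the sound speed $c_s$ satisfies there the {\sl physical vacuum} condition
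\begin{equation}\label{pv}
0<|\nabla (c_s^2)|<\infty .
\end{equation}
The motion near equilibrium is therefore a degenerate free boundary problem.

If we write $\Theta^{-1}=1+\eps^2b$ and let $\eps\to0$, we formally obtain the {\sl anelastic equations} in the fixed domain $\Omega$:
\begin{equation}\label{anel}
\del_tv+v\cdot\nabla v+\nabla\pi=\bar b\,\nabla w,\qquad
\dv(w^\alpha v)=0,\qquad
\del_t\bar b+v\cdot\nabla\bar b=0 .
\end{equation}
They go back to Ogura and Phillips \cite{OP} and Gough \cite{Gough}, and they are a standard model of convection in atmospheres and stars. Vacuum is present already in the original example, since an isentropic atmosphere under uniform gravity, $w=1-x_3$, has finite height. In two dimensions, with $\gamma=2$ and $\Theta=1$, the system \eqref{euler} is the shallow water system over the bottom $-w$, and \eqref{anel} reduces to the lake equations with a depth that vanishes at the shore.

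We recall some earlier work. Away from vacuum, the low Mach number limit of smooth flows was established by Klainerman and Majda \cite{KM}, Schochet \cite{Sch}, M\'etivier and Schochet \cite{MS} and Alazard \cite{Al}, among others. The anelastic limit was proved for weak solutions of viscous systems by Masmoudi \cite{Mas} and by Feireisl, M\'alek, Novotn\'y and Stra\v{s}kraba \cite{FMNS}. The result closest to ours is due to Bresch and M\'etivier \cite{BM2}, who treated smooth inviscid flows whose background density is bounded from below; see also \cite{BKL}. With a free surface, incompressible limits are known for liquids, whose density stays positive, and for prepared data \cite{LL,MRS}. Limit systems with a vanishing density or depth have been studied in their own right in \cite{BM1,AL,LT}.

For fixed $\eps$, the local theory under the condition \eqref{pv} is due to Coutand and Shkoller \cite{CS} and Jang and Masmoudi \cite{JM}. See also \cite{CLS} for a priori estimates, Ifrim and Tataru \cite{IT} for an Eulerian theory at low regularity, and Lannes and M\'etivier \cite{LM} for the one-dimensional shoreline problem. These theories work on the acoustic time scale, which is of order $\eps$ in \eqref{euler}. To our knowledge, neither a lifespan independent of $\eps$ nor the convergence to \eqref{anel} has been obtained for the Euler equations with a vacuum boundary, even for well-prepared data.

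The purpose of this paper is to prove both, for ill-prepared data. Such data generate sound waves whose velocity is of order one, and the free boundary oscillates with an acceleration of order $1/\eps$. Our starting point is an idea which Jang, LeFloch and Masmoudi \cite{JLM} used for relativistic fluids. The energy estimate is only asked to control a divergence, and the full gradient is then recovered, in weighted norms, from a curl twisted by a positive definite matrix. This suits the present problem, because the singular operator in \eqref{euler} acts on the velocity only through a weighted divergence and drops out of the equation for the curl.

In Section \ref{sec:2} we derive the equations for the material derivatives and for the vorticity. Section \ref{sec:3} contains the main results, Theorems \ref{th1} and \ref{th2}, and their proofs. Section \ref{sec:4} discusses some consequences and the scope of the results.

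\section{Formulation for low Mach number flows}\label{sec:2}

\subsection{The equilibrium and the unknowns}

Let $d\geq2$. The ambient space $\MM$ is either $\RR^d$, in which case we put $\Sigma=\emptyset$, or $\mathbb T^{d-1}\times(0,\infty)$, with the rigid ground $\Sigma=\{x_d=0\}$. We assume throughout that $w\in C^\infty(\overline\MM)$ and that
\begin{equation}\label{hypw}
\begin{gathered}
\Omega=\{w>0\}\text{ is nonempty and connected},\qquad \limsup_{|x|\to\infty}w<0,\\
\nabla w\neq0\text{ on }\Gamma:=\{w=0\},\qquad w>0\text{ on }\Sigma .
\end{gathered}
\end{equation}
We fix a collar $\{|w|\leq\delta_1\}$, disjoint from $\Sigma$, in which $\nabla w\ne0$. The gradient lines of $w$ identify it with $\Gamma\times[-\delta_1,\delta_1]$.

For $0<\eps\leq1$ we introduce
\[
h:=(\rho\Theta)^{1/\alpha}=w+\eps\sigma,\qquad m:=\Theta^{-1}=1+\eps^2b,
\]
together with $D_t:=\del_t+u\cdot\nabla$ and $\Tcal:=\eps D_t$. In the gas region $\Omega(t)$, the system \eqref{euler} becomes
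\begin{equation}\label{sys}
\begin{aligned}
&m\,\Tcal u+\nabla\sigma=\eps b\nabla w,\\
&\alpha\Tcal\sigma+h\dv u+\alpha u\cdot\nabla w=0,\\
&\Tcal b=0 .
\end{aligned}
\end{equation}
The second equation is equivalent to $\alpha D_th+h\dv u=0$. In particular, the measure $h^\alpha dx$ is transported by the flow. The free boundary moves with the fluid, and $u^d=0$ on $\Sigma$.

\subsection{States and notation}

A {\sl state} consists of a nonempty bounded open set $\Omega'\subset\MM$ with smooth boundary $\Sigma\cup\Gamma'$, and of functions $\sigma,u,b\in C^\infty(\overline{\Omega'})$ such that $h>0$ on $\Omega'\cup\Sigma$ and $h=0$ on $\Gamma'$. For example, when $\eps$ is small one may take arbitrary smooth functions near $\overline\Omega$ and restrict them to $\{w+\eps\sigma>0\}$.

A state is {\sl compatible} if $\Tcal^ju^d=0$ on $\Sigma$ for all $j\geq0$, where $\Tcal^ju$ is computed from \eqref{sys}. This is the usual necessary condition at a wall, and it is void if $\MM=\RR^d$. No compatibility condition is imposed on $\Gamma'$.

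A {\sl smooth solution} on $[0,T]$ is a family of states solving \eqref{sys} on $\Omega(t)=\eta(t,\Omega(0))$. Here the flow $\eta$ of $u$ is a smooth family of embeddings of $\overline{\Omega(0)}$ which preserve $\Sigma$, and $(\sigma,u,b)\circ\eta$ is smooth on $[0,T]\times\overline{\Omega(0)}$.

We shall work with states satisfying
\begin{equation}\label{geo}
\eps\|\sigma\|_{C^2(\overline{\Omega'})}\leq\delta_0,\qquad \eps^2|b|\leq 1/2,
\end{equation}
where $\delta_0\ll\delta_1$ depends only on $w$. Then $\Gamma'\subset\{|w|\leq\delta_0\}$, and $h$ is strictly monotone along the gradient lines in the collar. Hence \eqref{pv} holds, and $\Gamma'$ is the graph over $\Gamma$ of a function with $C^2$ norm $O(\delta_0)$. Shifting the collar coordinate by this function, multiplied by a fixed cutoff, gives a diffeomorphism $\psi:\overline\Omega\to\overline{\Omega'}$. We write
\[
\widetilde f:=f\circ\psi .
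\]
If $\sigma$ is bounded in $C^k$, then $\psi-\mathrm{id}=O(\eps)$ in $C^k$.

For a vector field $V$ we denote its Jacobian matrix by $\nabla V$ and set
\[
\Curl V:=\nabla V-(\nabla V)^T,\qquad
\Dcal V:=h\dv V+\alpha V\cdot\nabla h=h^{1-\alpha}\dv(h^\alpha V).
\]
Spatial multi-indices are denoted by $\mu$, and $1_l$ is the $l$-th unit multi-index. For $\beta>-1$ we write
\[
\|f\|_\beta^2:=\int_{\Omega'}h^\beta|f|^2\,dx .
\]
The corresponding space is $L^2_\beta$, and $H^k_\beta$ consists of the functions whose derivatives of order at most $k$ lie in $L^2_\beta$.

\subsection{Material derivatives}

Consider a smooth solution satisfying \eqref{geo}, and put $u_j:=\Tcal^ju$. We call $\del^\mu u_j$ and $\del^\mu b$ {\sl basic terms}, of {\sl order} $2|\mu|+j$ and $2|\mu|$ respectively. The {\sl excess} of a product of basic terms of orders $n_1,\dots,n_r$ is $\sum_i(n_i-2)_+$.

The symbol $\Rcal_n$ stands for any finite sum of such products, with coefficients that are fixed smooth functions of $(x,\eps,m)$, in which each factor has order at most $n$ and each product has excess at most $n$. From
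\begin{equation}\label{comm}
[\Tcal,\del_l]=-\eps\,\del_lu\cdot\nabla,\qquad \Tcal x=\eps u,\qquad \alpha\Tcal h=-\eps h\dv u,
\end{equation}
we obtain the rules
\[
\Tcal\Rcal_n=\Rcal_{n+1},\qquad \nabla\Rcal_n=\Rcal_{n+2}.
\]
Indeed, $[\Tcal,\del^\mu]u_j$ is a sum of terms $\eps\,\del^{\mu'}u\,\del^{\mu''}u_j$ with $|\mu'|,|\mu''|\geq1$ and $|\mu'|+|\mu''|=|\mu|+1$, and these have the same excess as $\del^\mu u_j$. The same holds for $b$. Moreover, if $n\geq2$, multiplication by a basic term of order at most $2$ preserves $\Rcal_n$.

The first equation in \eqref{sys} gives $\nabla\sigma=\Rcal_1$, and then \eqref{comm} gives $\nabla\Tcal^j\sigma=\Rcal_{j+1}$. Applying $\Tcal$ to that equation, we find
\[
mu_2+\nabla\Tcal\sigma-\eps(\nabla u)^T\nabla\sigma=\eps^2b(\nabla^2w)u .
\]
By induction,
\begin{equation}\label{momj}
mu_{j+1}+\nabla\Tcal^j\sigma-\eps(\nabla u_{j-1})^T\nabla\sigma=\eps\Rcal_j,\qquad j\geq1 .
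\end{equation}
In the same way, the second equation in \eqref{sys} gives
\begin{equation}\label{massj}
\alpha\Tcal^{j+1}\sigma+h\dv u_j+\alpha u_j\cdot\nabla w=\eps(hc_j+c_j'),\qquad j\geq0 .
\end{equation}
Here $c_0=c_0'=0$. For $j\geq1$, the only factors of $c_j=\Rcal_{j+1}$ are $\nabla u_0,\dots,\nabla u_{j-1}$, and the only factors of $c'_j=\Rcal_{j-1}$ are $u_0,\dots,u_{j-1}$.

The third term in \eqref{momj} is of too high an order to be treated as a source. We absorb it into the {\sl good unknowns}
\[
s_0:=\sigma,\qquad s_j:=\Tcal^j\sigma-\eps u_{j-1}\cdot\nabla\sigma\quad(j\geq1).
\]

\subsection{Vorticity}

Let $\omega:=\Curl u$. The curl of the first equation in \eqref{sys} reads
\[
m\Curl u_1=\eps\big((\nabla w-\eps u_1)\otimes\nabla b-\nabla b\otimes(\nabla w-\eps u_1)\big).
\]
Thus $\Curl u_1=\eps\Rcal_2$, and $D_t\omega=\Rcal_2$ by \eqref{comm}. Further differentiation yields
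\begin{gather}
\Curl u_j=\eps\Rcal_{j+1}\qquad(j\geq1),\label{curlj}\\
D_t\del^\mu\omega=\Rcal_{2|\mu|+2},\qquad D_t\del^\mu b=\Rcal_{2|\mu|}.\label{transport}
\end{gather}
No negative power of $\eps$ occurs in \eqref{transport}.

\subsection{The differentiated system}

We collect the remaining identities that will be used.

\begin{proposition}
For every $j\geq0$, the pair $(u_j,s_j)$ satisfies the symmetric system
\begin{equation}\label{sym}
mD_tu_j+\eps^{-1}\nabla s_j=F_j,\qquad \alpha D_ts_j+\eps^{-1}\Dcal u_j=g_j,
\end{equation}
with $u_j^d=0$ on $\Sigma$. Here $F_0=b\nabla w$, $g_0=\alpha u\cdot\nabla\sigma$, and for $j\geq1$
\[
F_j=\Rcal_j-(\nabla^2\sigma)u_{j-1},\qquad g_j=hc_j+c_j'-\alpha u_{j-1}\cdot\Tcal\nabla\sigma .
\]
Furthermore,
\begin{equation}\label{div0}
\Dcal u_j=-\alpha s_{j+1}+\eps(hc_j+c_j')
\end{equation}
and
\begin{equation}\label{div1}
\begin{split}
&h\nabla(\dv u_j-\eps c_j)+(\dv u_j)\nabla h+\alpha(\nabla u_j)^T\nabla h\\
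&\qquad=\alpha mu_{j+2}-\alpha(\nabla^2w)u_j+\eps\Rcal_{j+1}.
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
Since $\nabla w=\nabla h-\eps\nabla\sigma$, the identity \eqref{div0} is the same as \eqref{massj}. For $j=0$, the system \eqref{sym} is contained in \eqref{sys}. For $j\geq1$ it follows from \eqref{momj}, \eqref{div0} and $\Tcal s_j=s_{j+1}-\eps u_{j-1}\cdot\Tcal\nabla\sigma$. To obtain \eqref{div1}, take the gradient of \eqref{massj} and eliminate $\nabla\Tcal^{j+1}\sigma$ by \eqref{momj}.
\end{proof}

\section{The free boundary problem at low Mach number}\label{sec:3}

\subsection{Main results}

All constants may depend on $w$, $\alpha$ and $d$. We set
\[
\ell:=\lceil\alpha/2\rceil+\lfloor d/2\rfloor+1,\qquad N_0:=4\ell+8 .
\]
For $N\geq N_0$, the energy is
\[
\begin{split}
\Ecal_N:={}&\sum_{j\leq N}\int_{\Omega(t)}\big(mh^\alpha|u_j|^2+\alpha h^{\alpha-1}s_j^2\big)\,dx\\
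&+\sum_{2|\mu|\leq N-2}\|\del^\mu\omega\|_\alpha^2+\sum_{2|\mu|\leq N}\|\del^\mu b\|_\alpha^2 .
\end{split}
\]
Let $\Acal_n$ be the sum of the norms $\|f\|_\alpha$ of all basic terms $f$ of order at most $n$. The norm that we want to control is
\[
\Ncal_N:=\Acal_N+\|\nabla u_{N-1}\|_{\alpha+1}+\|\sigma\|_{\alpha-1}.
\]
Finally, $M_N$ denotes the largest $L^\infty$ norm of a basic term of order at most $N/2+3$.

\begin{theorem}[Uniform existence]\label{th1}
Let $\gamma>1$ and let $w$ satisfy \eqref{hypw}. For every $R>0$ there are $T>0$ and $\eps_0>0$ with the following property. If $0<\eps\leq\eps_0$, every compatible initial state with
\[
\|(\sigma,u,b)(0)\|_{C^{N_0}(\overline{\Omega(0)})}\leq R
\]
generates a unique smooth solution of \eqref{sys} on $[0,T]$. This solution satisfies \eqref{geo}, and hence \eqref{pv}. For every $k$,
\begin{equation}\label{unif}
\sup_{0\leq t\leq T}\Big(\|(\sigma,u,b)(t)\|_{C^k(\overline{\Omega(t)})}
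+\eps^{-1}\|\psi(t)-\mathrm{id}\|_{C^k(\overline\Omega)}\Big)\leq C_k,
\end{equation}
where $C_k$ depends only on $k$, on $R$, and on a bound for the data in $C^{\max(N_0,2k+2\ell)}$.
\end{theorem}

Let $P$ be the orthogonal projection of $L^2(\Omega;w^\alpha dx)^d$ onto the orthogonal complement of the gradients $\nabla H^1_\alpha$. A smooth field $v$ satisfies $Pv=v$ if and only if $\dv(w^\alpha v)=0$ in $\Omega$ and $v^d=0$ on $\Sigma$. Solutions of \eqref{anel} are always understood to satisfy the latter condition.

\begin{theorem}[Anelastic limit]\label{th2}
Consider a family of compatible initial states which is bounded in $C^k$ for every $k$, and such that $(\widetilde\sigma^\eps,\widetilde u^\eps,\widetilde b^\eps)(0)\to(\sigma_{\rm in},u_{\rm in},b_{\rm in})$ in $C^\infty(\overline\Omega)$ as $\eps\to0$. Let $T$ be given by Theorem \ref{th1}.

{\rm (i)} The system \eqref{anel} has a unique solution $(v,\bar b)\in C^\infty([0,T]\times\overline\Omega)$ with data $(Pu_{\rm in},b_{\rm in})$. For every $k$,
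\[
(P\widetilde u^\eps,\widetilde b^\eps)\to(v,\bar b)\quad\text{in }C([0,T];C^k(\overline\Omega)),
\]
and $\widetilde u^\eps\to v$ weakly-$*$ in $L^\infty(0,T;H^k(\Omega))$.

{\rm (ii)} Suppose also that $\sigma_{\rm in}=0$ and $Pu_{\rm in}=u_{\rm in}$. Let $[0,T_1]$ be any interval on which the solution $(v,\bar b)$ exists and is smooth. Then, for small $\eps$, the solutions of \eqref{sys} exist on $[0,T_1]$, and for every $k$
\[
(\widetilde\sigma^\eps,\widetilde u^\eps,\widetilde b^\eps)\to(0,v,\bar b)\quad\text{in }C([0,T_1];C^k(\overline\Omega)).
\]
\end{theorem}

Theorem \ref{th1} rests on three lemmas. The first two concern a smooth solution satisfying \eqref{geo} and an integer $N\geq N_0$. The constants $C$ and the increasing functions $C(\cdot)$ may depend on $N$, but not on $\eps$ or on the solution.

\begin{lemma}[Energy estimates]\label{lemE}
One has $\frac{d}{dt}\Ecal_N\leq C(M_N)\,(1+\Ecal_N+\Ncal_N^2)$.
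\end{lemma}

\begin{lemma}[Gradient estimates]\label{lemG}
One has $\Ncal_N\leq\big(C+\eps\,C(M_N)\big)\big(1+\Ecal_N^{1/2}\big)$.
\end{lemma}

\begin{lemma}[Local existence]\label{lemL}
For fixed $\eps$, every compatible state satisfying \eqref{geo} generates a smooth solution on some time interval. Two smooth solutions with these data coincide as long as both exist.
\end{lemma}

In \cite{JM,JLM} the equations are differentiated in space. Here this would produce commutators of size $1/\eps$, because the singular operator has variable coefficients. We therefore differentiate the symmetric system by $\Tcal$ only, and obtain all spatial derivatives from the divergence and the curl. The weighted estimate needed for this, Lemma \ref{lemDC}, holds at every order with a fixed weight, and its constant involves only two derivatives of $h$.

Several other ingredients are borrowed. Combining the derivatives $(\eps\del_t)^j$ with vorticity estimates is the usual method away from vacuum \cite{Sch,Al,BM2}. The good unknowns are of Alinhac's type \cite{Ali}; their use with material derivatives and a counting of orders follows \cite{IT}. Lemma \ref{lemL} is a variant of the results of \cite{CS,JM,IT}. We prove it because we need it in $C^\infty$ and with gravity, entropy and a ground. The proof uses the Nash--Moser theorem, as Lindblad \cite{Lin} did for liquids and Makino \cite{Mak} for spherically symmetric stars.

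\subsection{Hardy inequality and weighted div-curl estimates}

In this subsection $(\Omega',h)$ comes from a state satisfying \eqref{geo}. We use the following standard facts \cite{Kuf}. For $\beta>-1$, Hardy's inequality gives
\begin{equation}\label{hardy}
\|f\|_\beta\leq C\big(\|f\|_{\beta+2}+\|\nabla f\|_{\beta+2}\big).
\end{equation}
The space $C^\infty(\overline{\Omega'})$ is dense in $H^k_\alpha$. The space $H^1_\alpha$ embeds continuously in $L^2_{\alpha-1}$ and compactly in $L^2_\alpha$. Applying \eqref{hardy} $\lceil\alpha/2\rceil$ times and then the Sobolev inequality, we get
\begin{equation}\label{sob}
\|f\|_{L^\infty}\leq C\|f\|_{H^\ell_\alpha}.
\end{equation}
The constants are uniform under \eqref{geo}. Since $N/2+3+2\ell\leq N-1$ for $N\geq N_0$, it follows that
\begin{equation}\label{low}
M_N\leq C\Acal_{N-1}.
\end{equation}

The first div-curl relation is a form of the integration by parts used in \cite{JM,JLM}.

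\begin{lemma}\label{lemHalf}
If $V$ is smooth on $\overline{\Omega'}$ and $V^d=0$ on $\Sigma$, then
\[
\|\nabla V\|_{\alpha+1}\leq C\big(\|\Dcal V\|_{\alpha-1}+\|\Curl V\|_{\alpha+1}+\|V\|_\alpha\big).
\]
\end{lemma}

\begin{proof}
Multiply the identity
\[
\del_i\del_j(V^iV^j)=\tr\big((\nabla V)^2\big)+(\dv V)^2+2V\cdot\nabla\dv V
\]
by $h^{\alpha+1}$ and integrate by parts. There are no boundary terms. Since $\tr((\nabla V)^2)=|\nabla V|^2-\frac12|\Curl V|^2$, we obtain
\[
\begin{split}
\|\nabla V\|_{\alpha+1}^2+\frac1\alpha\|\dv V\|_{\alpha+1}^2
={}&\frac{\alpha+1}{\alpha}\|\Dcal V\|^2_{\alpha-1}+\frac12\|\Curl V\|_{\alpha+1}^2\\
&+(\alpha+1)\int h^\alpha\,\nabla^2h(V,V)\,dx .
\end{split}
\]
This implies the estimate.
\end{proof}

For a vector field $V$ and functions $K_\mu$, $|\mu|=k$, define
\[
\begin{split}
\Pcal_\mu:={}&h\nabla(\del^\mu\dv V-K_\mu)+(\del^\mu\dv V)\nabla h\\
&+\sum_l\mu_l\,\del_lh\,\nabla\del^{\mu-1_l}\dv V+\alpha(\nabla\del^\mu V)^T\nabla h .
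\end{split}
\]
When $K_\mu=0$, this is the part of $\nabla\del^\mu\Dcal V$ in which $h$ is differentiated at most once.

\begin{lemma}\label{lemDC}
Let $k\geq0$, and let $G$ be a smooth field of symmetric positive definite matrices on $\overline{\Omega'}$. If $V$ and $K_\mu$ are smooth on $\overline{\Omega'}$ and $V^d=0$ on $\Sigma$, then $\|\nabla^{k+1}V\|_\alpha\leq CZ$, where
\[
Z:=\sum_{|\mu|=k}\big(\|\Pcal_\mu\|_\alpha+\|K_\mu\|_\alpha+\|\Curl(G\del^\mu V)\|_\alpha\big)+\|V\|_{H^k_\alpha}.
\]
The constant depends only on $k$, $\|G\|_{C^1}$ and $\|G^{-1}\|_{L^\infty}$.
\end{lemma}

\begin{proof}
Put $X:=\|\nabla^{k+1}V\|_\alpha$. We call a number {\sl negligible} if it is bounded by $\delta X+C_\delta Z$ for every $\delta>0$, with $C_\delta$ depending only on $\delta$ and on the quantities listed in the statement. A function is negligible if its $L^2_\alpha$ norm is. We must show that $X$ is negligible. We write $A\simeq B$ if $|A-B|$ is at most $X+Z$ times a negligible number. Note that $\|f\|_\alpha^2\simeq0$ implies that $f$ is negligible.

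For any field $U$, the matrix $L=G^{1/2}(\nabla U)G^{-1/2}$ satisfies $\tr(L^2)=|L|^2-\frac12|L-L^T|^2$. Also $G\nabla U-(\nabla U)^TG=\Curl(GU)+O(|U|)$. Hence, pointwise,
\begin{equation}\label{point}
C^{-1}|\nabla U|^2\leq\tr\big((\nabla U)^2\big)+C|\Curl(GU)|^2+C|U|^2 .
\end{equation}

\medskip
\noindent\textbf{Step 1 - the function $h\nabla^{k+1}V$ is negligible.}
Let $Q_\mu:=\del^\mu\dv V-K_\mu$. The definition of $\Pcal_\mu$ gives
\begin{equation}\label{Q}
\|Q_\mu\|_\alpha+\|h\nabla Q_\mu\|_\alpha\leq C(X+Z).
\end{equation}
Thus $h^{1+\alpha/2}Q_\mu$ is $O(X+Z)$ in the unweighted space $H^1(\Omega')$. It is $O(Z)$ in $H^{-1}(\Omega')$, since it differs from the divergence of $U:=h^{1+\alpha/2}\del^\mu V$ by $O(Z)$ in $L^2$. The inequality $\|f\|_{L^2}\leq\delta\|f\|_{H^1}+C_\delta\|f\|_{H^{-1}}$ shows that $hQ_\mu$ is negligible, and so is $h\,\del^\mu\dv V$.

If $\mu_d=0$, then $U=0$ on $\Gamma'$ and $U^d=0$ on $\Sigma$. Therefore $\int\tr((\nabla U)^2)=\int(\dv U)^2$, and \eqref{point} shows that $h\nabla\del^\mu V$ is negligible.

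For the other $\mu$ we use induction on $\mu_d$. Let $V'=\del^\mu V$. For $i<d$, the function $h\del_iV'$ is negligible by the induction hypothesis. The map $\xi\mapsto((G\xi)_1,\dots,(G\xi)_{d-1},\xi^d)$ has a bounded inverse. Hence $\del_dV'$ is a bounded linear combination of $\dv V'$, $\Curl(GV')$, $V'$ and the $\del_iV'$ with $i<d$. This completes the induction.

\medskip
\noindent\textbf{Step 2 - a triangular system near the vacuum.}
Let $\zeta$ be a fixed cutoff, supported in the collar and equal to $1$ on $\{|w|\leq\delta_1/2\}$. In the collar we define
\[
\kappa:=\nabla h\cdot G^{-1}\nabla h,\qquad e_0:=\kappa^{-1}G^{-1}\nabla h,\qquad e_l:=\del_l-(\del_lh)e_0\quad(1\leq l\leq d).
\]
We identify vector fields with derivations, so that $e_0h=1$ and $e_lh=0$ for $l\geq1$. Regard $(Q_\mu)$ as a symmetric $k$-tensor $Q$. For $I\in\{0,\dots,d\}^k$ set
\[
Y_I:=\zeta\,\nabla^kV(e_{i_1},\dots,e_{i_k}),\qquad q_I:=\zeta\,Q(e_{i_1},\dots,e_{i_k}).
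\]
The fields $e_i$ span $\RR^d$, and $h$ is bounded from below where $\zeta\neq1$. By Step 1, it suffices to prove that each $\nabla Y_I$ is negligible. We argue by induction on the number $r$ of zeros in $I$, and write $Y=Y_I$, $q=q_I$. We have
\begin{equation}\label{small}
\|Y\|_\alpha+\|q-\dv Y\|_\alpha+\|\Curl(GY)\|_\alpha\leq CZ,
\end{equation}
and \eqref{Q} holds for $q$.

Contract the tensor $(\zeta\Pcal_\mu)$ with $e_{i_1},\dots,e_{i_k}$. In the sum over $l$ in $\Pcal_\mu$, only the $r$ fields $e_0$ contribute. Let $I'$ be obtained from $I$ by deleting one zero. If we expand the divergence by $\del_l=e_l+(\del_lh)e_0$, that sum becomes
\[
r(\nabla Y)^T\nabla h+r\sum_{l=1}^d\nabla Y^l_{(l,I')}+O(|\nabla^kV|).
\]
The middle term is absent if $r=0$, and is negligible by the induction hypothesis otherwise. Moving $\zeta$ and the $e_i$ inside the gradients in the other terms costs $O(h|Q|+|\nabla^kV|)$. Therefore, with $a:=\alpha+r$,
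\begin{equation}\label{model}
f:=h\nabla q+q\nabla h+a(\nabla Y)^T\nabla h\quad\text{is negligible}.
\end{equation}

\medskip
\noindent\textbf{Step 3 - two multipliers.}
Put $Y':=e_0Y$. Since $\nabla h=\kappa Ge_0$, the curl bound in \eqref{small} gives
\[
\|(\nabla Y)^T\nabla h-\kappa GY'\|_\alpha\leq CZ .
\]
Step 1 gives $\int h^{\alpha+1}(q^2+|\nabla Y|^2)\simeq0$. Integrating by parts, and using \eqref{Q} and \eqref{small} to replace $\dv Y$ by $q$, we find
\[
\begin{split}
\int h^{\alpha+1}\nabla q\cdot Y'+(\alpha+1)\int h^\alpha q\,\nabla h\cdot Y'
&\simeq\int(\dv Y)\,e_0(h^{\alpha+1}q)\\
&\simeq\int q\,e_0(h^{\alpha+1}q)\simeq\frac{\alpha+1}{2}\int h^\alpha q^2 .
\end{split}
\]
The scalar products of $f$ with $h^\alpha Y'$ and with $h^\alpha qe_0$ therefore give
\begin{align*}
\int h^\alpha\Big(a\kappa\,GY'\cdot Y'-\alpha q\,\nabla h\cdot Y'+\frac{\alpha+1}2q^2\Big)&\simeq0,\\
\int h^\alpha\Big(aq\,\nabla h\cdot Y'+\frac{1-\alpha}2q^2\Big)&\simeq0 .
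\end{align*}
Add $\alpha/a$ times the second relation to the first. The mixed terms cancel. Since $a\geq\alpha$, the coefficient of $q^2$ is
\[
\frac{\alpha+1}{2}+\frac{\alpha(1-\alpha)}{2a}\geq\frac12 .
\]
Hence $Y'$, $q$ and $\dv Y$ are negligible.

Finally, $e_1,\dots,e_d$ annihilate $h$, so two integrations by parts give
\[
\sum_{i,j=1}^d\int h^\alpha\big(e_iY^j\,e_jY^i-e_iY^i\,e_jY^j\big)=O(\|Y\|_\alpha\|\nabla Y\|_\alpha)\simeq0 .
\]
Since $\del_iY=e_iY+(\del_ih)Y'$, we deduce that $\int h^\alpha\tr((\nabla Y)^2)\simeq0$. By \eqref{point} and \eqref{small}, $\nabla Y$ is negligible.
\end{proof}

We also need the corresponding solvability statement. Let $\Vcal$ be the space of fields $Y\in L^2_\alpha$ for which there is $\nu\in L^2_{\alpha-1}$ with
\[
\int h^\alpha Y\cdot\nabla\varphi\,dx=-\int h^{\alpha-1}\nu\varphi\,dx\qquad\text{for all }\varphi\in H^1_\alpha .
\]
We then write $\Dcal Y=\nu$. With the graph norm, $\Vcal$ is a Hilbert space. Its smooth elements are the smooth fields with $Y^d=0$ on $\Sigma$.

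\begin{lemma}\label{lemS}
Fix $(\Omega',h)$ and $G$ as above. For $F\in L^2_\alpha$ and $\nu\in L^2_{\alpha-1}$ with $\int h^{\alpha-1}\nu=0$, there is a unique $Y=\Scal(F,\nu)\in\Vcal$ such that
\[
GY-F\in\nabla H^1_\alpha,\qquad \Dcal Y=\nu .
\]
The operator $\Scal$ is bounded into $L^2_\alpha$, and it is bounded from $H^k_\alpha\times H^k_\alpha$ to $H^k_\alpha$ for every $k\geq1$. In particular, $P$ is bounded on every $H^k_\alpha(\Omega)$.
\end{lemma}

\begin{proof}
Write $Y=G^{-1}(\nabla\chi+F)$. The Lax--Milgram lemma in $H^1_\alpha/\RR$ gives existence, uniqueness and the $L^2_\alpha$ bound. If $Y$ is smooth, then $\Curl(GY)=\Curl F$, and the $H^k_\alpha$ bound follows from Lemma \ref{lemDC} by induction on $k$. By density, it remains to check that $\chi$ is smooth when $F$ and $\nu$ are. Away from $\Gamma'$ this is standard elliptic regularity. Near $\Gamma'$ it is classical as well (compare \cite{BG}), and we recall the argument.

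Use local coordinates $(y,z)$, where $z=h$ and $y$ is constant along $G^{-1}\nabla h$. The problem takes the form
\[
\del_z(z^\alpha A\,\del_z\chi)+z^\alpha L\chi=z^{\alpha-1}g,\qquad z^\alpha\del_z\chi\big|_{z=0}=0,
\]
where $A>0$ and $g$ are smooth, and $L$ is a second-order operator in $y$ with smooth coefficients. Difference quotients show that all $y$-derivatives of $\chi$ are locally in $H^1_\alpha$. Integrating in $z$, we get
\begin{equation}\label{ode}
(A\,\del_z\chi)(y,z)=\int_0^1s^{\alpha-1}\big(g(y,sz)-sz\,(L\chi)(y,sz)\big)\,ds .
\end{equation}
By the Cauchy--Schwarz inequality, all $y$-derivatives of $\del_z\chi$ are $O(1+z^{(1-\alpha)/2})$. Those of $\chi$ are therefore $O(z^{-p})$ with $p=\alpha/2$. Each use of \eqref{ode} replaces $p$ by $(p-1)_+$. Hence all $y$-derivatives of $\chi$ are bounded, and then Lipschitz continuous. Differentiating \eqref{ode} repeatedly in $z$ proves smoothness.
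\end{proof}

\subsection{Proof of Lemma \ref{lemE}}

In a product of excess at most $N+1$, all factors but one have order at most $N/2+3$. Hence
\begin{equation}\label{prod}
\|\Rcal_n\|_\alpha\leq C(M_N)(1+\Acal_n),\qquad n\leq N .
\end{equation}
By \eqref{hardy}, we have $\|u_i\|_{\alpha-1}+\|\nabla u_i\|_{\alpha+1}\leq C\Acal_N$ for $i\leq N-2$. For $i=N-1$ the same holds with $\Ncal_N$ in place of $\Acal_N$. In view of the form of $c_j$ and $c_j'$, this gives
\begin{equation}\label{cj}
\|hc_j+c_j'\|_{\alpha-1}\leq
\begin{cases}
C(M_N)(1+\Acal_N),& j\leq N-1,\\
C(M_N)(1+\Ncal_N),& j=N.
\end{cases}
\end{equation}
The functions $\nabla\sigma$, $\Tcal\nabla\sigma$ and $\nabla^2\sigma$ are bounded by $C(M_N)$. Therefore
\[
\|F_j\|_\alpha+\|g_j\|_{\alpha-1}\leq C(M_N)(1+\Ncal_N),\qquad j\leq N .
\]

The measure $h^\alpha dx$ and the function $m$ are transported, and $\alpha D_t(h^{-1})=h^{-1}\dv u$. So \eqref{sym} yields
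\[
\begin{split}
\frac{d}{dt}\int\big(mh^\alpha|u_j|^2+\alpha h^{\alpha-1}s_j^2\big)
={}&-\frac2\eps\int\dv(h^\alpha s_ju_j)+2\int h^\alpha F_j\cdot u_j\\
&+\int h^{\alpha-1}\big(2g_js_j+s_j^2\dv u\big).
\end{split}
\]
The singular term vanishes, because $h=0$ on the free boundary and $u_j^d=0$ on $\Sigma$. The other terms are bounded by $C(M_N)(1+\Ecal_N+\Ncal_N^2)$.

For the remaining part of $\Ecal_N$, we use $\frac d{dt}\|f\|_\alpha^2=2\int h^\alpha f\cdot D_tf$ together with \eqref{transport} and \eqref{prod}. This proves the lemma. \qed

\subsection{Proof of Lemma \ref{lemG}}

Clearly $\Acal_0+\|\sigma\|_{\alpha-1}\leq C\Ecal_N^{1/2}$. Let $1\leq n\leq N$. Among the basic terms of order $n$, the energy controls $u_n$ and the derivatives of $b$. The others are the components of $\nabla^{k+1}u_j$ with $2k+2+j=n$. To these we apply Lemma \ref{lemDC} with
\[
V=u_j,\qquad G=I,\qquad K_\mu=\eps\,\del^\mu c_j=\eps\Rcal_{n-1}.
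\]

Apply $\del^\mu$, with $|\mu|=k$, to \eqref{div1}. The left-hand side produces $\Pcal_\mu$ and terms of two further kinds. The first are products of $\nabla^ih$, $2\leq i\leq k+1$, with a derivative of $u_j$ that is a basic term of order at most $n-2$. The second are the products $\eps\nabla^ih\,\nabla^{k+1-i}c_j$ with $1\leq i\leq k$. Since $\nabla^ih=\nabla^iw+\eps\Rcal_{2i-1}$ and $2k+1\leq n-1$, we obtain
\[
\Pcal_\mu=\alpha m\,\del^\mu u_{j+2}+\sum_{|\mu'|\leq k}a_{\mu\mu'}(x)\,\del^{\mu'}u_j+\eps\Rcal_{n-1},
\]
where the coefficients $a_{\mu\mu'}$ are determined by $w$. The term $\Curl\del^\mu u_j$ is part of the energy if $j=0$. If $j\geq1$, it equals $\eps\Rcal_{n-1}$ by \eqref{curlj}. Lemma \ref{lemDC} and \eqref{prod} now give
\[
\|\nabla^{k+1}u_j\|_\alpha\leq C\big(\|\nabla^ku_{j+2}\|_\alpha+\Acal_{n-1}+\Ecal_N^{1/2}\big)+\eps C(M_N)(1+\Acal_{n-1}).
\]
The first term on the right has order $n$ and one spatial derivative fewer. By induction on $k$,
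\[
\Acal_n\leq C\big(\Acal_{n-1}+\Ecal_N^{1/2}\big)+\eps C(M_N)(1+\Acal_{n-1}).
\]
Induction on $n$ then gives the desired bound for $\Acal_N$.

Finally, Lemma \ref{lemHalf}, combined with \eqref{div0}, \eqref{curlj}, \eqref{prod} and \eqref{cj}, gives
\[
\|\nabla u_{N-1}\|_{\alpha+1}\leq C\big(\|s_N\|_{\alpha-1}+\|u_{N-1}\|_\alpha\big)+\eps C(M_N)(1+\Acal_N).
\]
This completes the proof. \qed

\subsection{Proof of Lemma \ref{lemL}}

In this subsection $\eps$ is fixed, constants may depend on the data, and we take $t/\eps$ as the new time variable. The weighted spaces and the operator $\Dcal$ refer to the initial domain $\Omega_0$ and the initial function $h_0$.

\medskip
\noindent\textbf{Step 1 - the Lagrangian formulation.}
Let $J:=\det\nabla\eta$. In Lagrangian coordinates, $m$ is independent of time and $h=h_0J^{-1/\alpha}$. The problem is
\[
\Fcal(\eta):=m\,\eta_{tt}+(\nabla\eta)^{-T}\nabla(h_0J^{-1/\alpha})-m\,(\nabla w)(\eta)=0,
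\]
with $\eta^d=0$ on $\Sigma$, $\eta(0)=\mathrm{id}$ and $\eta_t(0)=\eps u(0)$. The equation determines the Taylor series of $\eta$ at $t=0$. By compatibility and Borel's lemma, there is a smooth $\eta_*$ with this Taylor series and with $\eta_*^d=0$ on $\Sigma$. Then $\Fcal(\eta_*)$ is {\sl flat}, that is, it vanishes to infinite order at $t=0$. We fix an interval $[0,\tau_0]$ on which $\eta_*(t)$ is close to the identity in $C^1$.

Write a variation of $\eta$ as $(\nabla\eta)W$. It preserves the condition on $\Sigma$ if and only if $W^d=0$ there. We have $\delta J=\dv(JW)$, and hence
\[
\delta h-W\cdot\nabla h=-c\,\Dcal W,\qquad c:=\alpha^{-1}J^{-1/\alpha}.
\]
The variation of $(\nabla\eta)^{-T}\nabla h$ is
\[
(\nabla\eta)^{-T}\nabla(\delta h-W\cdot\nabla h)+(W\cdot\nabla)\big((\nabla\eta)^{-T}\nabla h\big).
\]
After multiplication by $(\nabla\eta)^T$, the linearized equation is therefore the second-order symmetric system
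\begin{equation}\label{lin}
GW_{tt}+B_1W_t+B_0W-\nabla\Pi=f,\qquad \Pi=c\,\Dcal W,
\end{equation}
where $G:=m(\nabla\eta)^T\nabla\eta$. The matrices $B_0,B_1$ are smooth functions of $x$ and of the derivatives $\del_t^j\del^\mu\eta$ with $j+2|\mu|\leq6$.

We use the norms
\[
|f|_n:=\max_{j+2|\mu|\leq2n}\ \sup_{[0,\tau_0]\times\Omega_0}|\del_t^j\del^\mu f|,
\]
and consider smooth $\eta$ with $\eta^d=0$ on $\Sigma$ and $|\eta-\eta_*|_3$ small. Interpolation, first in $x$ and then in $t$, gives for $\lambda\geq1$
\begin{equation}\label{interp}
|\del_t^j\del^\mu f|_0\leq C_n\lambda^{j+2|\mu|}\big(|f|_0+\lambda^{-2n}|f|_n\big),\qquad j+2|\mu|\leq2n .
\end{equation}
Given $n>\ell$, we choose $\lambda^{2n}=1+|\eta|_{n+3}$ and put $[f]:=|f|_0+\lambda^{-2n}|f|_n$. Let $B$ be any smooth function of $x$ and of the above derivatives of $\eta$. By \eqref{interp} and the chain rule,
\begin{equation}\label{coef}
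|\del_t^j\del^\mu B|_0\leq C_n\lambda^{j+2|\mu|},\qquad j+2|\mu|\leq2n .
\end{equation}
This applies to all the coefficients that occur below.

\medskip
\noindent\textbf{Step 2 - time derivatives.}
Let $f$ be smooth and flat. We solve \eqref{lin} with zero data by Galerkin's method in the time-independent space $\Vcal$. Set
\[
E_j^2:=\int h_0^\alpha\big(G\del_t^{j+1}W\cdot\del_t^{j+1}W+|\del_t^jW|^2\big)+\int h_0^{\alpha-1}c^{-1}|\del_t^j\Pi|^2 .
\]
Differentiate the weak formulation $j$ times and test with $\del_t^{j+1}W$. The pressure term becomes $\int h_0^{\alpha-1}\del_t^j\Pi\,\del_t^{j+1}(\Pi/c)$. Applying \eqref{coef} to $G_t$, $(1/c)_t$, $B_0$ and $B_1$, we get
\[
\frac d{dt}E_j^2\leq C_nE_j\Big(\sum_{i=0}^j\lambda^iE_{j-i}+\lambda^j[f]\Big),\qquad E_j(0)=0 .
\]
Gronwall's lemma and induction give
\begin{equation}\label{time}
E_j\leq C_n\lambda^j[f],\qquad j\leq2n .
\end{equation}
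Since $n$ is arbitrary, we obtain a unique flat solution $W\in C^\infty([0,\tau_0];\Vcal)$. The equation shows that $\Pi\in C^\infty([0,\tau_0];H^1_\alpha)$.

\medskip
\noindent\textbf{Step 3 - spatial derivatives.}
By Lemma \ref{lemS},
\begin{equation}\label{odeW}
W_{tt}=\Scal(t)\big(f-B_1W_t-B_0W,\ (\Pi/c)_{tt}\big).
\end{equation}
The operator $\Scal(t)$ depends smoothly on $t$ in each of the norms of that lemma, since a change of $G$ can be moved into the argument $F$. Suppose that $\Pi\in C^\infty([0,\tau_0];H^k_\alpha)$ for some $k\geq1$. Then \eqref{odeW} is a linear differential equation for $W$ both in $L^2_\alpha$ and in $H^k_\alpha$. Hence $W\in C^\infty([0,\tau_0];H^k_\alpha)$, and \eqref{lin} gives $\Pi\in C^\infty([0,\tau_0];H^{k+1}_\alpha)$. By induction and \eqref{sob}, $W$ is smooth.

We claim that
\begin{equation}\label{space}
\sup_t\|\nabla^k\del_t^jW\|_\alpha\leq C_n\lambda^{j+2k}[f],\qquad j+2k\leq2n .
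\end{equation}
For $k=0$ this follows from \eqref{time}. For $k\geq1$ we use induction on $k$, and for fixed $k$ on $j$. We have $\Dcal W=\Pi/c$, and $\nabla\Pi$ is given by \eqref{lin}. Thus $\nabla^k\Dcal\del_t^jW$ involves at most $k-1$ spatial and $j+2$ time derivatives of $W$, together with time derivatives of $\Pi$. By \eqref{coef}, \eqref{time} and the induction hypothesis,
\[
\|\nabla^k\Dcal\del_t^jW\|_\alpha\leq C_n\lambda^{j+2k}[f].
\]
Next, write the first three terms of \eqref{lin} as $(GW)_{tt}+(B_1'W)_t+B_0'W$. With $\del_t^{-1}:=\int_0^t$, we obtain the twisted curl equation
\[
\Curl(GW)=\Curl\big(\del_t^{-2}(f-B_0'W)-\del_t^{-1}(B_1'W)\big).
\]
Apply $\del^\mu\del_t^j$ with $|\mu|=k-1$. If $j\geq1$, the induction hypothesis gives
\[
\|\Curl(G\del^\mu\del_t^jW)\|_\alpha\leq C_n\lambda^{j+2k}[f].
\]
If $j=0$, the same holds with the additional term $C_n\int_0^t\|\nabla^kW\|_\alpha\,ds$, whose constant is independent of $\lambda$. Lemma \ref{lemDC}, followed by Gronwall's lemma when $j=0$, proves \eqref{space}. By \eqref{sob} we arrive at the tame estimate
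\begin{equation}\label{tame}
|W|_{n-\ell}\leq C_n\big(|f|_n+(1+|\eta|_{n+3})|f|_0\big).
\end{equation}

\medskip
\noindent\textbf{Step 4 - the nonlinear problem.}
We use the following form of the Nash--Moser theorem \cite[Theorems II.3.1.1 and III.1.1.1]{Ham}. A smooth tame map from an open subset of a tame Fr\'echet space to a tame Fr\'echet space is locally invertible if its derivative is bijective at every point and the family of inverses is continuous and tame.

Let $\mathbb E$ be the space of smooth flat vector fields on $[0,\tau_0]\times\overline{\Omega_0}$, graded by the norms $|\cdot|_n$. Let $\mathbb E_\Sigma$ be the subspace defined by $\xi^d=0$ on $\Sigma$. Both are tame spaces. Indeed, on a torus this follows from the Littlewood--Paley decomposition adapted to the scaling $(\lambda t,\lambda^2x)$. Seeley extension, performed separately in $t$ and in $x$, is bounded in each norm $|\cdot|_n$. Flatness is restored by subtracting the Seeley extension of the restriction to $t\leq0$, and the condition on $\Sigma$ by subtracting a cutoff times the trace. Thus our spaces are tame direct summands of the space on a torus.

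The map $\xi\mapsto\Fcal(\eta_*+\xi)-\Fcal(\eta_*)$ sends a neighborhood of $0$ in $\mathbb E_\Sigma$ to $\mathbb E$. It is smooth and tame by \eqref{interp} and the chain rule. Its derivative is bijective by Steps 2 and 3. The inverses are tame by \eqref{tame}, and they are continuous by the same estimate applied to differences. The image of the map therefore contains a neighborhood of $0$.

Let $\vartheta$ be a compactly supported cutoff equal to $1$ on $[0,1]$. Since $\Fcal(\eta_*)$ is flat, $-\vartheta(t/\tau)\Fcal(\eta_*)$ tends to $0$ in $\mathbb E$ as $\tau\to0$. For small $\tau$ it is the image of some $\xi$, and then $\Fcal(\eta_*+\xi)=0$ on $[0,\tau]$.

For uniqueness, let $\eta$ and $\eta+\xi$ be smooth solutions which agree, with their velocities, up to time $t_0\geq0$. Shortly after $t_0$, the field $W=(\nabla\eta)^{-1}\xi$ solves \eqref{lin} with $|f|\leq C\|\xi(t)\|_{C^2}^2$. Since $\xi$ is bounded in every $C^k$, interpolation gives $\|\xi\|_{C^2}^2\leq C\|\xi\|_\alpha$. The energy estimate of Step 2 becomes $\frac d{dt}E_0^2\leq CE_0^2$, so that $\xi=0$. \qed

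\subsection{Proof of Theorem \ref{th1}}

By \eqref{sys} and \eqref{comm}, the functions $\Tcal^j(\sigma,u)$ are polynomials in the spatial derivatives of $(\sigma,u,b)$ of order at most $j$, with coefficients bounded uniformly in $\eps$. Hence $\Ecal_N(0)$ and $\Ncal_N(0)$ are bounded in terms of the $C^N$ norm of the data.

First take $N=N_0$. Let $K=K(R)$ bound $\Ecal_N(0)+\Ncal_N(0)$, and put
\[
K_1:=K+(C+1)\big(1+\sqrt{2K+1}\,\big),
\]
where $C$ is the constant of Lemma \ref{lemG}. For small $\eps$, the data satisfy \eqref{geo} strictly, and Lemma \ref{lemL} gives a maximal smooth solution. Consider an interval $[0,t]$ on which \eqref{geo} holds and $\Ncal_N\leq2K_1$. There, $M_N$ and $\|\sigma\|_{C^2}$ are bounded in terms of $K_1$, by \eqref{low} and $\nabla\sigma=\Rcal_1$. We choose $\eps_0=\eps_0(R)$ so small that \eqref{geo} holds with half its constants and that $\eps C(M_N)\leq1$ in Lemma \ref{lemG}. Lemmas \ref{lemE} and \ref{lemG} give
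\[
\frac d{dt}\Ecal_N\leq C(R)(1+\Ecal_N).
\]
If $t\leq T:=(\log2)/C(R)$, it follows that $\Ecal_N\leq2K+1$, and hence that $\Ncal_N\leq K_1$. By continuity, these bounds hold on $[0,T]$ as long as the solution exists.

For $N>N_0$ we use induction, with the same $T$ and $\eps_0$. By \eqref{low}, a bound for $\Ncal_{N-1}$ gives a bound for $M_N$. Lemmas \ref{lemE} and \ref{lemG} then give a linear differential inequality for $\Ecal_N$, and so a bound for $\Ncal_N$ which is independent of $\eps$. Together with \eqref{sob}, this proves \eqref{unif} as long as the solution exists.

Suppose that the maximal time of existence $T_*$ is at most $T$. For fixed $\eps$, the bounds \eqref{unif} and the equations control all derivatives of $\eta$ and of $(\sigma,u,b)\circ\eta$, and the maps $\eta(t)$ are uniformly bi-Lipschitz. The solution therefore extends smoothly to $T_*$, where it defines a compatible state satisfying \eqref{geo}. Lemma \ref{lemL} continues it beyond $T_*$. The two pieces join smoothly, since the equations determine all time derivatives. This contradiction proves the theorem. \qed

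\subsection{Proof of Theorem \ref{th2}}

\noindent\textbf{Step 1 - the weak limit.}
As in \cite{LiM}, we use the fact that the interaction of sound waves with each other is a gradient. By \eqref{unif} and \eqref{transport}, the functions $\omega^\eps$ and $b^\eps$ are uniformly Lipschitz in $(t,x)$ on compact subsets of $[0,T]\times\Omega$. On such sets, $u^\eps$ and $b^\eps$ differ from $\widetilde u^\eps$ and $\widetilde b^\eps$ by $O(\eps)$, together with their spatial derivatives. Along a subsequence we thus have, for every $k$,
\[
\widetilde u^\eps\overset{*}{\rightharpoonup}v\ \text{ in }L^\infty(0,T;H^k),\qquad
\widetilde b^\eps\to\bar b\ \text{ in }C([0,T];C^k),
\]
and $\omega^\eps\to\Curl v$ locally uniformly. The second equation in \eqref{sys} gives $w\dv v+\alpha v\cdot\nabla w=0$. Also $v^d=0$ on $\Sigma$, so that $Pv=v$. The equation $D_tb^\eps=0$ passes to the limit as well.

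Let $\varphi\in C_c^\infty(\Omega)^d$ be divergence-free. We have $u\cdot\nabla u=\omega u+\frac12\nabla|u|^2$ and $(m-1)D_tu=\eps b\,\Tcal u=O(\eps)$. Hence, for small $\eps$,
\[
\frac d{dt}\int u^\eps\cdot\varphi\,dx=\int\big(b^\eps\nabla w-\omega^\eps u^\eps\big)\cdot\varphi\,dx+O(\eps).
\]
It follows that, uniformly in $t$,
\begin{equation}\label{weak}
\int_\Omega\widetilde u^\eps(t)\cdot\varphi\ \longrightarrow\ \int_\Omega u_{\rm in}\cdot\varphi+\int_0^t\!\!\int_\Omega\big(\bar b\nabla w-v\cdot\nabla v\big)\cdot\varphi .
\end{equation}
Such test fields are dense in the orthogonal complement of $\nabla H^1(\Omega)$ in $L^2(\Omega)^d$; see \cite[Chapter I]{Tem}. So \eqref{weak} holds for $\varphi=w^\alpha y$ whenever $Py=y$. By Lemma \ref{lemS} and \eqref{sob}, the fields $P\widetilde u^\eps(t)$ remain in a compact subset of each $C^k(\overline\Omega)$. Therefore $P\widetilde u^\eps\to v$ in $C([0,T];C^k)$, and
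\[
v(t)=Pu_{\rm in}+\int_0^tP\big(\bar b\nabla w-v\cdot\nabla v\big)\,ds .
\]
Thus $(v,\bar b)$ solves \eqref{anel}, and the equations show that it is smooth in time.

The difference $(v',b')$ of two smooth solutions of \eqref{anel} satisfies
\[
\frac d{dt}\int w^\alpha\big(|v'|^2+|b'|^2\big)\leq C\int w^\alpha\big(|v'|^2+|b'|^2\big).
\]
Hence the limit is unique, and the whole family converges. This proves (i).

\medskip
\noindent\textbf{Step 2 - well-prepared data.}
Extend $h$ by zero outside $\Omega(t)$, and set
\[
\begin{split}
\Ucal^\eps&:=\frac1{\eps^2}\int_\MM\Big(\frac{\alpha h^{\alpha+1}}{\alpha+1}-wh^\alpha+\frac{w_+^{\alpha+1}}{\alpha+1}\Big)dx\\
&\phantom{:}=\frac{\alpha}{\eps^2}\int_\MM\int_w^h(s-w)\,s_+^{\alpha-1}\,ds\,dx,
\end{split}
\]
where $s_+^{\alpha-1}:=0$ for $s\leq0$. The inner integral is nonnegative, and only values with $|s-w|\leq\eps\|\sigma\|_{L^\infty}$ contribute to it. Moreover, $\int(w+r)_+^{\alpha-1}dx$ is bounded for $|r|\leq\delta_0$. For each compact set $\Omega_1\subset\Omega$ and small $\eps$, we deduce that
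\[
C(\Omega_1)^{-1}\|\sigma^\eps\|_{L^2(\Omega_1)}^2\leq\Ucal^\eps\leq C\|\sigma^\eps\|_{L^\infty}^2 .
\]
From $\alpha D_th+h\dv u=0$ we get $\frac d{dt}\Ucal^\eps=\eps^{-1}\int h^\alpha u\cdot\nabla\sigma$. Consequently
\[
\int_{\Omega(t)}h^\alpha\Big(\frac m2|u|^2-bw\Big)dx+\Ucal^\eps
\]
is conserved. Likewise, $\int_\Omega w^\alpha(\frac12|v|^2-\bar bw)$ is conserved by \eqref{anel}. Under the assumptions of (ii), the first quantity converges to the second at $t=0$. By (i) and the orthogonality of $P$,
\[
\frac12\int_\Omega w^\alpha|(1-P)\widetilde u^\eps|^2dx+\Ucal^\eps\longrightarrow0
\]
uniformly on $[0,T]$. With \eqref{unif}, this gives the convergence claimed in (ii) on $[0,T]$.

Now take $R=1+\sup_{[0,T_1]}\|(v,\bar b)\|_{C^{N_0}}$, and let $T=T(R)$. If $T<T_1$, the states at time $T$ again satisfy the assumptions of (ii), and for small $\eps$ their $C^{N_0}$ norm is at most $R$. We can therefore repeat the argument with the same time step. After finitely many steps we reach $T_1$. \qed

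\section{Concluding observations}\label{sec:4}

\subsection{The lake equations}

Take $\MM=\RR^2$, $\gamma=2$ and $b=0$. Then $h$ is the depth of the water, $w$ is the depth at rest, and $\eps$ is the Froude number. The lake may contain islands. Theorems \ref{th1} and \ref{th2} show that the shallow water equations with a moving shoreline have a lifespan independent of $\eps$, that the shoreline stays within $O(\eps)$ of its rest position in every $C^k$, and that the limit velocity solves
\[
\del_tv+v\cdot\nabla v+\nabla\pi=0,\qquad \dv(wv)=0 .
\]
This is the degenerate system studied in \cite{BM1,AL}, for a depth with a simple zero at the shore.

\subsection{Small perturbations of a gas at rest}

If $(\rho,u,\Theta)$ solves \eqref{euler}, then $(\rho,\eps u,\Theta)(\eps t,x)$ solves the same system with $\eps=1$. Theorem \ref{th1} therefore gives a lower bound for the lifespan near equilibrium. Smooth compatible data for which $h-w$ and $u$ are $O(\delta)$, and $\Theta-1$ is $O(\delta^2)$, in $C^{N_0}$, generate a smooth solution for a time at least $c/\delta$. No symmetry or irrotationality is required.

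\subsection{Compatibility at the ground}

When $\Sigma\neq\emptyset$, all data that vanish near $\Sigma$ are compatible. More generally, every well-prepared limit datum is attained in Theorem \ref{th2}. Indeed, the $j$-th compatibility condition expresses $\del_d^ju^d$ (for even $j$) or $\del_d^j\sigma$ (for odd $j$) on $\Sigma$ through normal derivatives of lower order and their tangential derivatives, and it depends smoothly on $\eps$. At $\eps=0$, all these conditions hold for $(0,u_{\rm in},b_{\rm in})$ if $Pu_{\rm in}=u_{\rm in}$. Solving them recursively changes each normal derivative by $O(\eps)$. Borel's lemma then gives compatible data at distance $O(\eps)$ from the limit datum in every $C^k$.

\subsection{Final remark}

We have taken the gravitational field to be prescribed and the ground to be flat, and we have used the classical scaling $\Theta-1=O(\eps^2)$. Self-gravitating stars and stronger stratifications are not covered. For ill-prepared data, we do not claim that the smooth solutions persist for the whole lifespan of the limit, since the sound waves do not disperse and may steepen.

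\end{document}
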